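\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=purple]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\dd}{\mathrm{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The roughening transition of integer-valued height functions\\ with an arbitrary monotone potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
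\maketitle

\begin{abstract}
We prove that the phase of an integer-valued height function on the square lattice, with an even potential $V$ which is non-decreasing in $|n|$ and has $V(0)=0$, is determined up to absolute constants by the single number $z=\max_{n\ge1}ne^{-2V(n)}$. If $z$ is large, then on large tori the variance of the height difference between $x$ and $y$ is at least of order $z^2\log|x-y|$. If $z$ is small, the surface is flat. We make no assumption of convexity and impose no upper bound on the growth or the second differences of $V$. Hard constraints are allowed, and the cost $V(1)$ of a unit step may be arbitrarily large in the rough phase.

We further prove that every finite even potential which is eventually non-decreasing and grows faster than logarithmically has a rough phase at high temperature. This includes double-well polynomials.

Our proof uses neither duality nor the FKG or Ginibre inequalities. It removes the constraints $h(x)\in\ZZ$ one at a time by an exact randomised move which is compatible with hard walls.
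\end{abstract}

\tableofcontents

\part{Introduction, results and background}

\section{Introduction and results}

We study the question of which integer-valued random surfaces over the square lattice are rough. Let $\TT_N=(\ZZ/N\ZZ)^2$ with $N$ even, and orient its edges to the right and upwards. A \emph{potential} is an even function $V:\ZZ\to\RR\cup\{+\infty\}$ with $V(0)=0$ and $\sum_ne^{-V(n)}<\infty$. The model is the probability measure
\begin{equation}\label{eq:model}
\PP[h]\ \propto\ \exp\Big[-\sum_{e}V(\nabla_eh)\Big]
\end{equation}
on functions $h:\TT_N\to\ZZ$ modulo constants, where $\nabla_eh$ is the increment of $h$ along the edge $e$. The best known cases are $V(n)=\beta n^2$ (the discrete Gaussian model) and $V(n)=\beta|n|$ (the solid-on-solid model).

Such surfaces are expected to have a roughening transition, whatever the details of the potential: they should be flat at low temperature and have logarithmically diverging variance at high temperature. See the survey of Velenik \cite[Section 1.3]{velenik}. Flatness at low temperature is known in wide generality, see Brandenberger and Wayne \cite{bw}. The difficulty lies in the rough phase.

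Fr\"ohlich and Spencer \cite{fs} established the rough phase for the discrete Gaussian and solid-on-solid models by a multiscale analysis of the Coulomb gas. Ott and Schweiger \cite{os} completed the variance bound for the second model, and extended the method to $|n|^p$ with $0<p\le2$ and to arbitrary boundary data. This method needs an analytic interpolation of the potential with a small second derivative. For the discrete Gaussian model the scaling limit is also known, at high temperature by Bauerschmidt, Park and Rodriguez \cite{bpr} and throughout the rough phase by the recent preprint \cite{openai}.

A second approach uses planar percolation. Lammers \cite{lammers} proved delocalisation on planar lattices of degree three for convex potentials with $V(1)\le\log2$. Aizenman, Harel, Peled and Shapiro \cite{ahps} and van Engelenburg and Lis \cite{vel} carried this to the square lattice for potentials which satisfy suitable correlation inequalities. Lammers \cite{lammers2} developed a dichotomy which gives the logarithmic rate, and Glazman and Lammers \cite{gl} treated the loop $O(2)$ and six-vertex models. Most recently Dario, van Engelenburg and Garban \cite{dveg} proved that there is a rough phase whenever $e^{-V}$ is a mixture of centred Gaussians. This class contains non-convex potentials, all of at most quadratic growth.

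Each of these results needs convexity, a Gaussian structure, or bounded second differences. For real-valued surfaces none of these is needed. The theorems of Brascamp, Lieb and Lebowitz \cite{bll} and Fr\"ohlich and Pfister \cite{fp} were extended by Mi{\l}o\'s and Peled \cite{mp}, using a method of Richthammer \cite{richthammer}, to non-convex potentials of any growth and to hard constraints, on the torus. Our aim is a theorem of similar scope for integer heights. In this setting one must also say where the transition lies.

\subsection{Results for monotone potentials}

We write $|\cdot|$ for the supremum norm and for the corresponding distance on $\TT_N$. The letters $c,C$ denote positive absolute constants which may change from line to line. As in \cite{cap}, a potential is \emph{monotone} if it is non-decreasing in $|n|$. For any potential set
\begin{equation}\label{eq:z}
z=z(V)=\sup_{n\ge1}\ ne^{-2V(n)}.
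\end{equation}
This number compares entropy with energy. Letting the heights range over $n$ values gains $\log n$ per site and costs at most $V(n)$ per edge, and there are two edges per site.

\begin{theorem}\label{thm:main}
There exist absolute constants $c,C>0$ such that the following holds for every monotone potential $V$, all even $N\ge N_0(V)$ and all $x,y\in\TT_N$.
\begin{enumerate}
\item Let $z\ge C$ and $|x-y|\ge C$. For every finite set $I\subset\ZZ$,
\begin{equation}\label{eq:rough}
\PP[h(x)-h(y)\in I]\le\frac{C|I|}{z\sqrt{\log|x-y|}}+\frac1{|x-y|}.
\end{equation}
In particular, $\Var[h(x)-h(y)]\ge cz^2\log|x-y|$.
\item We have $\PP[h(x)\ne h(y)]\le C\sqrt z$.
\end{enumerate}
\end{theorem}

Call a potential \emph{rough} if \eqref{eq:rough} holds for large $N$ and $|x-y|$ with some constant in place of $C/z$. Call it \emph{flat} if $\PP[h(x)=h(y)]\ge\frac12$ for all large $N$ and all $x,y$.

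\begin{theorem}\label{thm:transition}
Let $V:\ZZ\to\RR$ be even with $V(0)=0$. Suppose that $V(n)$ is non-decreasing for large $n$ and that $V(n)/\log n\to\infty$. Then $\beta V$ is rough for all small enough $\beta>0$. If moreover $V(n)>0$ for all $n\neq0$, then $\beta V$ is flat for all large enough $\beta$.
\end{theorem}

The growth condition only ensures that $\beta V$ is a potential for every $\beta>0$. Theorem \ref{thm:transition} covers the double wells $n^4-an^2$, and staircases with arbitrarily long treads and arbitrarily high steps.

Theorem \ref{thm:main} also applies far from high temperature. Take the square well, with $V(n)=J$ for $1\le|n|\le R$ and $V(n)=\infty$ for $|n|>R$. Here $z=Re^{-2J}$, so the surface is rough for $0\le J\le\frac12\log R-C$ and flat for $J\ge\frac12\log R+C$.

\begin{remark}
We do not show that the phase changes only once in the window $c\le z\le C$, and we give no upper bound on the variance. The constants are far from optimal. As in \cite{mp}, periodic boundary conditions are needed only for a chessboard estimate.
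\end{remark}

\subsubsection{Proof ideas}

Call the constraint $h(x)\in\ZZ$ a \emph{pin}. Without pins, one would prove \eqref{eq:rough} by adding a slowly varying function to $h$, as in Pfister's form of the Mermin--Wagner argument \cite{pfister,fp}. We therefore remove the pins, without changing the height at the point we observe.

To remove a pin we add $su$ to the surface, where $u$ is a bump function around the pin and $s\in(-1,1)$ is random. The move is a randomised rounding run backwards. If it succeeds, the new surface is exactly a gradient model with one pin fewer. If it fails, we condition on the gradients near the pin and try again at four times the scale. In two dimensions the energy of a bump does not depend on its scale, so a pin survives to scale $r$ with probability a large negative power of $r$. Pins which are close together are merged and passed to a larger scale. The competition between this decay and the number of pins is the same as in \cite{fs}. Our bookkeeping follows the hierarchical treatment of sparse noise by G\'acs \cite{gacs}.

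The main obstacle is the lack of any bound on the second differences of $V$. We first freeze a sparse set of bad edges, a device of Ioffe, Shlosman and Velenik \cite{isv}, and confine each remaining gradient to an interval by a convex barrier. The move is exact only if the walls of these barriers advance at every success. We strengthen the barriers as they advance, in such a way that a supermartingale keeps the gradients away from the walls at all scales.

The number $z$ enters when we show that bad edges are sparse. Like \cite{mp}, we use the chessboard estimate. The usual spanning tree bound on partition functions is too crude for general monotone potentials, and we replace it by an operator bound.

\subsection{Organisation of the paper}

In Part \ref{part:torus} we prove the estimates on the torus and Part 2 of Theorem \ref{thm:main}. In Part \ref{part:rough} we treat the rough phase. Section \ref{sec:one} states the key proposition, deduces the theorems from it, and constructs the move which removes one pin. Section \ref{sec:all} contains the multiscale argument.

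\part{The flat phase and the rarity of bad edges}\label{part:torus}

\section{Estimates on the torus}\label{sec:torus}

Write $w=e^{-V}$, so that $w(0)=1$. For $K\ge1$ we say that $w$ is \emph{$K$-regular} if
\[
w(n)\le Kw(k)\quad\text{whenever }|k|\le|n|,\qquad\text{and}\qquad\sum_n|w(n+1)-w(n)|\le K.
\]
A monotone potential gives a $2$-regular weight. For an integer $m\ge1$ define
\[
b_m(n)=1-\frac{\min_{|k|\le2m}w(n+k)}{w(n)}\in[0,1],
\]
with $b_m(n)=0$ if $w(n)=0$. This measures how far $w$ is from being constant near $n$. The goal of this section is the following proposition.

\begin{proposition}\label{prop:sparse}
The following hold for all sets of edges $A$, once $N$ is large enough in terms of $w$ and $m$.
\begin{enumerate}
\item If $z\le1$, then $\PP[\nabla_eh\ne0\text{ for all }e\in A]\le(Cz^{1/8})^{|A|}$.
\item If $z\ge1$ and $w$ is $K$-regular, then $\EE\big[\prod_{e\in A}b_m(\nabla_eh)\big]\le(C_Km/z)^{|A|/4}$, where $C_K$ depends only on $K$.
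\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Part 2 of Theorem \ref{thm:main}]
We may assume that $z$ is small. If $h(x)\ne h(y)$, the edge boundary of $\{v:h(v)=h(x)\}$ is dual to an edge-disjoint union of simple cycles. One of them either has length at least $N$, or is contractible and surrounds $x$ or $y$. There are at most $2\ell^24^\ell$ such cycles of length $\ell$. By Part 1 of Proposition \ref{prop:sparse},
\[
\PP[h(x)\ne h(y)]\le\sum_{\ell\ge4}2\ell^2(4Cz^{1/8})^\ell\le C\sqrt z.
\]
Monotonicity was not used.
\end{proof}

\subsection{The chessboard estimate and an operator bound}

A reflection of $\TT_N$ in a lattice line fixes two lines of vertices. Given the heights on these lines, the two halves of the torus are independent and are mirror images in law. The gradient field is therefore reflection positive, and the chessboard estimate applies (\cite{fils}; see \cite[Section 3]{mp} for gradient fields). It states that for bounded non-negative functions $F_1,\dots,F_k$ of the gradients around $k$ distinct faces,
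\[
\EE\Big[\prod_iF_i\Big]\le\prod_i\EE[F_i^*]^{1/N^2},
\]
where $F_i^*$ is the product of the $N^2$ images of $F_i$, one on each face, under repeated reflections in lattice lines.

For an even function $0\le a\le w$, let $Z(a)$ be the partition function in which the horizontal edges of the even rows have weight $a$ and all other edges have weight $w$. Let $b:\ZZ\to[0,1]$ be even. By symmetry we may assume that at least half of the edges of $A$ are horizontal. Attach $b(\nabla_eh)$ to the face above each such edge $e$. Since $b^2\le b$, we obtain
\begin{equation}\label{eq:chess}
\EE\Big[\prod_{e\in A}b(\nabla_eh)\Big]\le\Big(\frac{Z(bw)}{Z(w)}\Big)^{|A|/(2N^2)}.
\end{equation}

\begin{lemma}\label{lem:rows}
Let $W\ge w$ be an even, positive definite function on $\ZZ$. Let $\lambda(a)$ be the operator norm on $\ell^2(\ZZ)$ of the kernel $\sqrt{a(n)}\,W(n-k)\sqrt{a(k)}$. Then
\[
\limsup_{N\to\infty}Z(a)^{1/N^2}\le\sqrt{\lambda(a)\lambda(w)}.
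\]
\end{lemma}

\begin{proof}
Write $W(n-k)=\langle v_n,v_k\rangle$ for vectors $v_n$ in a real Hilbert space, and let $\Pi_n=\langle v_n,\cdot\rangle v_n$. For $s\in\ZZ$ the positive operator $\sum_na(n-s)\Pi_n$ equals $SS^*$, where $S\delta_n=\sqrt{a(n-s)}\,v_n$. Its norm is that of $S^*S$, which is $\lambda(a)$.

Number the rows $j=1,\dots,N$, and let $a_j\in\{w,a\}$ be the weight in row $j$. Fix the heights $s_1,\dots,s_N$ in column $0$. Bound the weights of the $N$ edges between columns $N-1$ and $0$ by $\max w$, and the vertical weights outside column $0$ by $W$. The sum over the remaining heights is then $\Tr[T_1\cdots T_N]$, where
\[
T_j=\sum_{n_1,\dots,n_{N-1}}\ \prod_{i=1}^{N-1}a_j(n_i-n_{i-1})\ \Pi_{n_1}\otimes\dots\otimes\Pi_{n_{N-1}},\qquad n_0=s_j.
\]
Every term is a positive operator. Summing over $n_{N-1}$, then over $n_{N-2}$, and so on, gives $\|T_j\|\le\lambda(a_j)^{N-1}$. Also $\Tr\,T_1=(W(0)\|w\|_1)^{N-1}$. The sum over column $0$ contributes at most $\|w\|_1^N$. Hence
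\[
Z(a)\le C(w,W)^N\prod_{j=2}^N\lambda(a_j)^{N-1},
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sparse}]
Write $\langle n\rangle=1+|n|$. The kernel $\langle n\rangle^{-1/4}\langle n-k\rangle^{-1/2}\langle k\rangle^{-1/4}$ has a finite norm $\Lambda$ on $\ell^2(\ZZ)$. This classical inequality of Hardy type follows from the Schur test with the function $\langle k\rangle^{-1/2}$, because
\[
\sum_k\langle n-k\rangle^{-1/2}\langle k\rangle^{-3/4}\le C\langle n\rangle^{-1/4}.
\]
For $t>0$ the function $(1+|n|/t)^{-1/2}$ is a mixture of the functions $e^{-s|n|}$ with $s>0$, so it is positive definite.

For Part 1 we may assume $z>0$. Take $W(n)=\sqrt2\langle n\rangle^{-1/2}$ and $b(n)=\mathbf 1_{\{n\ne0\}}$. By \eqref{eq:z} we have $w\le W$ and $bw\le\sqrt z\,W$. So $\lambda(w)\le2\Lambda$ and $\lambda(bw)\le2\Lambda\sqrt z$. Since $Z(w)\ge1$, Lemma \ref{lem:rows} and \eqref{eq:chess} give the claim.

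For Part 2, regularity and summability imply that $nw(n)\to0$, so $z=Rw(R)^2$ for some $R\ge1$. We have $w(n)\le\min\{K,\sqrt{z/|n|}\}$, so we may take
\[
W(n)=\sqrt2K(1+|n|/z)^{-1/2}\le\sqrt{2z}\,K\langle n\rangle^{-1/2}.
\]
This gives $\lambda(w)\le2K^2\Lambda z$. Next,
\[
b_m(n)w(n)\le\sum_{j=n-2m}^{n+2m-1}|w(j+1)-w(j)|,
\]
so $\|b_mw\|_1\le4mK$. Bounding the norm of a positive operator by its trace, we find $\lambda(b_mw)\le W(0)\|b_mw\|_1\le6K^2m$. Finally, the functions with values in $\{0,\dots,R-1\}$ which vanish at the origin give
\[
Z(w)\ge R^{N^2-1}(w(R)/K)^{2N^2}=R^{-1}(z/K^2)^{N^2}.
\]
Thus $(Z(b_mw)/Z(w))^{1/N^2}\le(C_Km/z)^{1/2}$ for large $N$, and we conclude by \eqref{eq:chess}.
\end{proof}

\part{The rough phase}\label{part:rough}

\section{Removing one integer constraint}\label{sec:one}

In this part we prove the following proposition, which holds for every potential.

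\begin{proposition}\label{prop:rough}
There exist absolute constants $\theta,C>0$ with the following property. Suppose that $m\ge C$ and that
\begin{equation}\label{eq:sparse}
\EE\Big[\prod_{e\in A}b_m(\nabla_eh)\Big]\le\theta^{|A|}\qquad\text{for all sets of edges }A.
\end{equation}
Then for all $x,y$ with $|x-y|\ge C$ and all finite $I\subset\ZZ$,
\[
\PP[h(x)-h(y)\in I]\le\frac{C|I|}{m\sqrt{\log|x-y|}}+\frac1{|x-y|}.
\]
\end{proposition}

\begin{proof}[Proof of Part 1 of Theorem \ref{thm:main} and of Theorem \ref{thm:transition}]
Let $w$ be $K$-regular, with $z$ large in terms of $K$, and put $m=\lfloor\theta^4z/C_K\rfloor$. Part 2 of Proposition \ref{prop:sparse} gives \eqref{eq:sparse} for large $N$. Proposition \ref{prop:rough} then gives \eqref{eq:rough} with constants depending only on $K$. In particular, no interval of length $c(K)z\sqrt{\log|x-y|}$ has probability more than $\frac12$, which gives the variance bound. Taking $K=2$ proves Part 1 of Theorem \ref{thm:main}.

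Now let $V$ be as in Theorem \ref{thm:transition}. As $\beta\to0$, the weight $e^{-\beta V}$ tends to $1$ on every finite set, and outside a fixed finite set it is non-increasing in $|n|$. So it is $3$-regular for small $\beta$, and $z(\beta V)\to\infty$. This proves roughness. If $V>0$ away from $0$, then $V(n)\ge c(V)\log(1+n)$ for $n\geq1$, so $z(\beta V)\to0$ as $\beta\to\infty$. Flatness follows from the proof of Part 2 of Theorem \ref{thm:main}.
\end{proof}

Write $B_r(v)$ for the box of radius $r$ around $v$, and $B_r=B_r(0)$. Fix $x,y$, normalise $h(y)=0$, and let $n=\lfloor|x-y|/4\rfloor$. We identify $B_{n+1}(x)$ with $B_{n+1}\subset\ZZ^2$, so that we must study $h(0)$. From now on $x$ and $y$ denote general points of $\ZZ^2$. The constant $\theta$ is chosen in Lemma \ref{lem:witness}, and $m$ and $n$ are taken large after all other constants have been fixed.

\subsection{Barriers and states}

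Let $f(\xi)=(1-\xi)^{-4}+(1+\xi)^{-4}$ for $|\xi|<1$, and $f(\xi)=\infty$ otherwise. This function is convex, and on $(-1,1)$ it satisfies
\begin{equation}\label{eq:f}
(1-|\xi|)^{-4}\le f(\xi)\le2(1-|\xi|)^{-4},\qquad f''(\xi)\le40(1-|\xi|)^{-6}.
\end{equation}
Choose $\gamma\in(0,1)$ such that $\frac12\int_{-1}^1e^{-\gamma f}\ge1-\theta$.

For each edge $e$ with an endpoint in $B_n$, independently, cut $\RR$ into intervals of length $2m$ with a uniformly random offset. Let $s_e$ be the centre of the interval containing $\nabla_eh$. For any function $\phi$ put
\[
\xi_e(\phi)=(\nabla_e\phi-s_e)/m.
\]
Given $h$, the variables $\xi_e(h)$ are independent and uniform on $(-1,1)$. Independently for each such edge, declare it \emph{active} with probability
\begin{equation}\label{eq:active}
\frac{\min_{|k-s_e|\le m}w(k)}{w(\nabla_eh)}\,e^{-\gamma f(\xi_e(h))},
\end{equation}
and \emph{frozen} otherwise. Given $h$, the edge $e$ is frozen with probability at most $b_m(\nabla_eh)+\theta$. Expanding the product over $e\in A$ and using \eqref{eq:sparse}, we find
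\begin{equation}\label{eq:frozen}
\PP[\text{all edges of }A\text{ are frozen}]\le(2\theta)^{|A|}.
\end{equation}

A \emph{state} consists of a random function $\phi:\ZZ^2\to\RR$, a $\sigma$-algebra $\cF$, and the following $\cF$-measurable data.
\begin{itemize}
\item \emph{Constraints.} These are a set called the exterior, which contains $\ZZ^2\setminus B_n$, a family of sets called rigid, and a set of sites called pins. They define a closed subgroup of $\RR^{B_n}$,
\[
G=\{g:\ g=0\text{ on the exterior},\ g\text{ is constant on each rigid set},\ g\in\ZZ\text{ at each pin}\}.
\]
\item \emph{Barriers.} Each active edge has a number $\tau_e\ge0$ and a measure $\nu_e$ on $[-\tau_e,\tau_e]$ with atoms at $\pm\tau_e$. They define
\[
U_e(\xi)=\int f(\xi+t)\,\nu_e(\dd t),\qquad H(\phi)=\sum_{e\text{ active}}U_e(\xi_e(\phi)).
\]
\end{itemize}
We require that the coset $\phi+G$ is $\cF$-measurable, and that
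\begin{equation}\label{eq:state}
\text{given }\cF,\ \phi\text{ has density proportional to }e^{-H}\text{ with respect to Haar measure on this coset.}
\end{equation}
All the measures $\nu_e$ we meet will have mass at most $2$; this is checked after \eqref{eq:budget}. The \emph{slack} of an active edge is
\[
d_e=1-|\xi_e(\phi)|-\tau_e.
\]
It is almost surely positive, since $H(\phi)<\infty$. For all other edges of $\ZZ^2$ we put $d_e=1$.

In the initial state, $\phi=h$ on $B_{n+1}$ and $\phi=0$ elsewhere. The exterior is $\ZZ^2\setminus B_n$, every site is a pin, the rigid sets are the frozen edges, and $\nu_e=\gamma\delta_0$. The $\sigma$-algebra $\cF$ is generated by the centres $s_e$, the set of frozen edges, the gradients on them, and the heights outside $B_n$. Multiplying \eqref{eq:model} by \eqref{eq:active} shows that \eqref{eq:state} holds.

We may always \emph{add constraints} chosen in an $\cF$-measurable way. This means replacing $G$ by the smaller group and adding the new coset to $\cF$. Property \eqref{eq:state} persists, because Haar measure disintegrates into Haar measures on the cosets of a closed subgroup. We may also discard any constraint which is implied by the others.

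\subsection{Attempts}

An \emph{attempt} is specified by $\cF$-measurable data $(x,u,B)$. Here $x\ne0$ is a pin, and $u\in G$ equals $1$ at $x$ and $0$ at all other pins. The box $B$ contains every edge on which $u$ is not constant. We say that these edges are \emph{moved} by the attempt. Put $a_e=|\nabla_eu|/m$, and define new barriers by
\[
\tilde\tau_e=\tau_e+a_e,\qquad\tilde\nu_e=\nu_e*\tfrac12(\delta_{a_e}+\delta_{-a_e})+a_e^2\,(\delta_{\tilde\tau_e}+\delta_{-\tilde\tau_e}).
\]
The convolution will make the move exact, and the two new atoms will control the slack. Let $\tilde H$ be the corresponding energy. For $|s|<1$ define
\[
p(s)=\frac{(1-|s|)\,e^{-\tilde H(\phi+su)}}{(1-|s|)\,e^{-H(\phi)}+|s|\,e^{-H(\phi+\sgn(s)u)}}.
\]
Using fresh randomness, the attempt has one of two outcomes.
\begin{itemize}
\item With probability $\int_{-1}^1p$ it \emph{succeeds}. We sample $s$ with density proportional to $p$, replace $\phi$ by $\phi+su$ and $H$ by $\tilde H$, and remove the pin at $x$.
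\item Otherwise it \emph{fails}. We keep $\phi$ and $H$, and make $B$ rigid.
\end{itemize}
In both cases we add the outcome and the new coset to $\cF$. We do not add the value of $s$. The origin will always be a pin, so $\phi(0)=h(0)$ throughout.

Let $\tilde d_e(s)=1-|\xi_e(\phi+su)|-\tilde\tau_e$, and let $\Gamma(s)=\sum_ea_e^2\,\tilde d_e(s)^{-4}$, the sum being over active edges. We set $\Gamma(s)=\infty$ if some $\tilde d_e(s)\le0$.

\begin{lemma}\label{lem:attempt}
We have $p(s)\le(1-|s|)e^{-\Gamma(s)}$, and so $\int p\le1$. After an attempt, \eqref{eq:state} holds again.
\end{lemma}

\begin{proof}
Let $\xi=\xi_e(\phi+su)$. The two points $\xi_e(\phi)$ and $\xi_e(\phi+\sgn(s)u)$ lie within $a_e$ of $\xi$, and their average with weights $1-|s|$ and $|s|$ is $\xi$. By convexity, the same average of the values of $U_e$ is at most $\frac12[U_e(\xi-a_e)+U_e(\xi+a_e)]$. Summing over $e$ and using \eqref{eq:f} gives
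\[
\tilde H(\phi+su)\ge(1-|s|)H(\phi)+|s|H(\phi+\sgn(s)u)+\Gamma(s).
\]
The bound on $p$ follows from the inequality between the arithmetic and geometric means.

Removing the pin at $x$ replaces $G$ by $G+\RR u$. Each point of the new coset is uniquely of the form $\psi+tu$, with $\psi$ in the old coset and $t\in[0,1)$. In these coordinates Haar measure is the old Haar measure times $\dd t$. For $t>0$ the point $\psi+tu$ is reached from $\psi$ with $s=t$, and from $\psi+u$ with $s=t-1$. Its unnormalised density on the event of success is therefore
\[
\frac{(1-t)e^{-H(\psi)}+te^{-H(\psi+u)}}{(1-t)e^{-H(\psi)}+te^{-H(\psi+u)}}\ e^{-\tilde H(\psi+tu)}=e^{-\tilde H(\psi+tu)}.
\]
If $H(\psi)=H(\psi+u)=\infty$ then this point is not reached, and the convexity argument above shows that $\tilde H(\psi+tu)=\infty$ too.

On the event of failure the density of $\phi$ is proportional to $(1-\int p)e^{-H}$. The first factor depends only on the gradients on moved edges. It is therefore constant on each coset once $B$ is rigid.
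\end{proof}

For $u\in G$, with $a_e=|\nabla_eu|/m$ as before, define
\[
Q(u)=1000\sum_ea_e^2\,d_e^{-6},\qquad F(t)=H(\phi+tu).
\]
Then $a_e\le\sqrt{Q(u)}\,d_e/30$ for every $e$. Within distance $d_e/15$ of $\xi_e(\phi)$, the bound \eqref{eq:f} gives $U_e''\le80(15/14)^6d_e^{-6}\le125\,d_e^{-6}$. Consequently
\begin{equation}\label{eq:hessian}
0\le F''(t)\le Q(u)\qquad\text{for }|t|\le Q(u)^{-1/2}.
\end{equation}
Given $\eta\in(0,1)$, call an attempt \emph{unlucky} if it fails although $Q(u)\le\eta$. After a failure the gradients in $B$ are $\cF$-measurable. So the event of being unlucky belongs to $\cF$ once the attempt is over.

\begin{lemma}\label{lem:unlucky}
Given $\cF$, an attempt is unlucky with probability at most $\eps(\eta)$, where $\eps(\eta)\to0$ as $\eta\to0$.
\end{lemma}

\begin{proof}
Suppose that $Q(u)\le\eta$ and $|s|\le1$. Since $2a_e\le d_e/15$, the bounds above give
\[
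\tilde H(\phi+su)-H(\phi+su)\le\sum_e\big(63\,a_e^2d_e^{-6}+6\,a_e^2d_e^{-4}\big)\le\eta.
\]
If $|F'(0)|\le\eta^{1/4}$, then $|F(s)-F(0)|\le2\eta^{1/4}$ by \eqref{eq:hessian}. Hence $p(s)\ge(1-|s|)e^{-5\eta^{1/4}}$, and the attempt fails with probability at most $5\eta^{1/4}$.

Let $T=\lfloor\eta^{-1/2}\rfloor$. On the event $\{Q(u)\le\eta,\ F'(0)<-\eta^{1/4}\}$, the bound \eqref{eq:hessian} gives
\[
e^{-H(\phi)}\le e^{1/2-T\eta^{1/4}}\,e^{-H(\phi+Tu)}.
\]
Translation by $Tu\in G$ preserves Haar measure on the coset. By \eqref{eq:state}, this event therefore has conditional probability at most $e^{1/2-T\eta^{1/4}}$. The case $F'(0)>\eta^{1/4}$ is symmetric. We may take $\eps(\eta)=5\eta^{1/4}+2e^{1/2-T\eta^{1/4}}$.
\end{proof}

The next lemma controls the slack. Let $\cG$ be the $\sigma$-algebra generated by everything that has happened before the attempt, including $\phi$ itself.

\begin{lemma}\label{lem:slack}
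Suppose that $a_e\le\alpha$ for all $e$, where $\delta:=1200\sqrt\alpha\le1$. Let $d_e$ and $d_e'$ be the slack before and after the attempt. Then for every $\cG$-measurable set $A$ of moved edges,
\[
\EE\Big[\prod_{e\in A}(d_e/d_e')^{600}\ \Big|\ \cG\Big]\le e^{2\delta|A|}.
\]
\end{lemma}

\begin{proof}
We may assume $A\ne\varnothing$. After a failure the product is $1$. After a success with shift $s$ we have $d_e'=\tilde d_e(s)\ge d_e-2a_e$. Applying $t\le1+t^4$ with $t=\sqrt{a_e}/d_e'$, we get
\[
\log\frac{d_e}{d_e'}\le\frac{2a_e}{d_e'}\le2\sqrt{a_e}\,\big(1+a_e^2\,\tilde d_e(s)^{-4}\big).
\]
So the product is at most $e^{\delta|A|+\delta\Gamma(s)}$. Since $\delta\le1$, we have $e^{\delta\Gamma}-1\le\delta e^{\Gamma}$. By Lemma \ref{lem:attempt}, the expectation is at most
\[
e^{\delta|A|}\Big(1+\int_{-1}^1p(s)\big(e^{\delta\Gamma(s)}-1\big)\,\dd s\Big)\le e^{\delta|A|}(1+\delta)\le e^{2\delta|A|}.\qedhere
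\]
\end{proof}

\section{Removing the integer constraints at all scales}\label{sec:all}

In this section we finish the proof of Proposition \ref{prop:rough}. For $k\ge0$ set
\[
J_k=k+3,\qquad\ell_k=2^{10J_k},\qquad L_0=\ell_0^3,\qquad L_{k+1}=\ell_kL_k,\qquad R_k=3\cdot4^{J_k}L_k.
\]
By induction $L_k\ge\ell_k^3$. We also have $R_k/L_{k+1}\le2^{-22-8k}$.

\subsection{Bump functions}

Successful attempts leave rigid boxes behind, and later bumps must be constant on them.

\begin{lemma}\label{lem:bump}
For each $j<k$ let $X_j\subset\ZZ^2$ be a set whose points are more than $L_{j+1}/4$ apart. Let $x\in\ZZ^2$ and let $r\ge L_k/10$ be an integer. There is a function $u:\ZZ^2\to[0,1]$ such that:
\begin{enumerate}
\item $u=1$ on $B_r(x)$ and $u=0$ outside $B_{3r}(x)$, and every edge with $\nabla_eu\ne0$ lies in $B_{4r}(x)\setminus B_r(x)$;
\item $u$ is constant on $B_{R_j}(v)$ for all $j<k$ and $v\in X_j$;
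\item $|\nabla_eu|\le2^k/r$ for all $e$, and $\sum_e|\nabla_eu|^4\le Cr^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\Phi_j:\RR^2\to\RR^2$ by
\[
\Phi_j(y)=v+(y-v)\big(2-4R_j/|y-v|\big)_+\qquad\text{if }|y-v|\le4R_j\text{ for some }v\in X_j,
\]
and $\Phi_j(y)=y$ otherwise. This map collapses the box of radius $2R_j$ around $v$ to the point $v$. It is $2$-Lipschitz and moves no point by more than $2R_j$. The composition $\Phi_{j-1}\circ\dots\circ\Phi_0$ thus moves no point by more than $L_j/100\le R_j$. Hence $\Phi=\Phi_{k-1}\circ\dots\circ\Phi_0$ is constant on each $B_{R_j}(v)$, and moves no point by more than $r/10$. Put
\[
u(y)=\min\Big\{1,\ \big(\tfrac52-|\Phi(y)-x|/r\big)_+\Big\}.
\]
Properties 1 and 2 follow.

Let $e$ be an edge with initial vertex $y$. Let $j$ be the largest index such that $y$ is within $6R_j$ of $X_j$, with $j=-1$ if there is none. The maps $\Phi_i$ with $i>j$ act trivially on the images of both endpoints of $e$, so $|\nabla_eu|\le2^{j+1}/r$. Since $r\ge L_{j+1}/10$, the number of sites of $B_{4r}(x)$ within $6R_j$ of $X_j$ is at most $C(r/L_{j+1})^2R_j^2\le Cr^22^{-16j}$. Summing over $j$ gives Property 3.
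\end{proof}

\subsection{The procedure}

All choices below are made according to fixed orderings of the sites. Let $\kappa$ be the largest integer with $L_\kappa\le n/2$.

\paragraph{The first stage.}
Go through the sites $x\in B_n\setminus\{0\}$ in order. If $x$ belongs to no rigid set, make the attempt $(x,\mathbf 1_{\{x\}},B_1(x))$. A \emph{defect} is an endpoint of a frozen edge or a site at which such an attempt failed. At the end, all rigid sets and all pins in $B_n\setminus\{0\}$ lie within distance $1$ of a defect. Let $\cP_0$ be the set of points of $L_0\ZZ^2$ within $L_0/2$ of a defect, and let $r_0=L_0$.

We then run the levels $k=0,\dots,\kappa-1$. At the start of level $k$ the constraints are exactly the following.
\begin{enumerate}
\item[(a)] The exterior is $\ZZ^2\setminus B_{n-L_k}$.
\item[(b)] The \emph{core} $B_{r_k}$ is rigid and $0$ is a pin. Here $r_k\le L_k$.
\item[(c)] For each $x$ in a set $\cP_k\subset L_k\ZZ^2$, the box $B_{L_k}(x)$ is rigid and $x$ is a pin.
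\item[(d)] For each $j<k$ and each $v$ in a set $X_j$, the box $B_{R_j}(v)$ is rigid. The points of $X_j$ are more than $L_{j+1}/4$ apart and lie outside $B_{L_{j+1}/2}$.
\end{enumerate}
These sets may overlap. For $k=0$ we reach this form by adding constraints.

\paragraph{Level $k$.}
Call $x\in\cP_k$ \emph{crowded} if there is $y\in\cP_k$ with $2L_k<|x-y|\le L_{k+1}/4$. Among the points which are not crowded, choose a maximal set with mutual distances greater than $2L_k$, and call its elements \emph{representatives}. These are then more than $L_{k+1}/4$ apart. If $y\in\cP_k$ is not crowded, then $B_{L_k}(y)\subset B_{3L_k}(x)$ for some representative $x$.

Consider in turn each representative $x$ with $L_{k+1}/2<|x|\le n-L_{k+1}/2$. Make $B_{3L_k}(x)$ rigid, and discard the pins in it other than $x$, which are now redundant. For $i=0,\dots,J_k-1$, until the first success, make the attempt $(x,u,B_{4r}(x))$, where $r=3\cdot4^iL_k$ and $u$ is given by Lemma \ref{lem:bump}. If there is a success, make $B_{R_k}(x)$ rigid and put $x$ into $X_k$.

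These are legitimate attempts. Indeed, $u$ is constant on the boxes in (d), and equals $1$ on the rigid box $B_r(x)$. It vanishes outside $B_{R_k}(x)$. It therefore vanishes on the exterior, on the core, and on all remaining boxes and pins of level $k$, whose centres are more than $L_{k+1}/4$ from $x$.

To finish the level, let $\cP_{k+1}$ consist of the points of $L_{k+1}\ZZ^2$ within $L_{k+1}/2$ of some $x\in\cP_k$ which is crowded or at which all $J_k$ attempts were made and failed. Put $r_{k+1}=L_{k+1}$ if $\cP_k$ meets $B_{L_{k+1}/2}$, and $r_{k+1}=r_k$ otherwise. Add the constraints (a)--(d) for $k+1$. They imply all the old constraints, which we discard. In particular, if no attempt was made at a representative $x$, then $B_{3L_k}(x)$ lies in the new core or in the new exterior.

\subsection{The slack along the procedure}

An edge is moved by at most two attempts of the first stage, for which $a_e\le\alpha:=1/m$. It is moved by at most one attempt of each level $k$, for which $a_e\le2^k/(mL_k)\le\alpha:=4^{-k}/m$. Summing over the attempts which move a given edge, we find
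\begin{equation}\label{eq:budget}
\sum\sqrt\alpha\le4m^{-1/2},\qquad\sum\alpha^2\le4m^{-2}.
\end{equation}
In particular the mass of $\nu_e$ never exceeds $\gamma+8m^{-2}\le2$. Let $d_e^*$ be the smallest value taken by $d_e$ during the whole procedure.

\begin{lemma}\label{lem:tails}
There is a constant $D$, depending only on $\gamma$, such that for large $m$, all finite sets of edges $A$ and all $t_e>0$,
\[
\PP[d_e^*<t_e\text{ for all }e\in A]\le\prod_{e\in A}D\,t_e^{600}.
\]
\end{lemma}

\begin{proof}
Put $D=2+\int_{-1}^1(1-|\xi|)^{-600}e^{-\gamma f(\xi)}\dd\xi$, which is finite. In the initial state the edges are independent given $h$, and \eqref{eq:active} is at most $e^{-\gamma f(\xi_e(h))}$. So initially $\EE[\prod_{e\in A}d_e^{-600}]\le(D/2)^{|A|}$.

Let $Y_e$ be the process $d_e^{-600}$, stopped when $d_e$ first falls below $t_e$. Let $\Sigma_e$ be the sum of $2400\sqrt\alpha$ over the attempts which have moved $e$, stopped at the same time. By Lemma \ref{lem:slack}, $\prod_{e\in A}Y_ee^{-\Sigma_e}$ is a supermartingale. By \eqref{eq:budget}, $\Sigma_e\le\log2$ for large $m$. At the end of the procedure we thus have $\EE[\prod_{e\in A}Y_e]\le D^{|A|}$, and Markov's inequality finishes the proof.
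\end{proof}

Let $i_0$ be an integer with $2^{i_0}\ge D$. For a box $B$, write $E(B)$ for the number of edges inside it. Call $B$ \emph{heavy} if, for some $i\ge i_0$, at least $8^{-i}E(B)$ of these edges satisfy $d_e^*<2^{-i/6}$.

\begin{lemma}\label{lem:heavy}
We have the following.
\begin{enumerate}
\item For any family of disjoint boxes, the probability that all are heavy is at most $\prod_B2^{-i_0}E(B)^{-12}$.
\item There is $C_1=C_1(i_0)$ with the following property. Let $u=\mathbf 1_{\{x\}}$ and $B=B_1(x)$, or let $u$ be as in Lemma \ref{lem:bump} and $B=B_{4r}(x)$. If $B$ is not heavy, then $Q(u)\le C_1m^{-2}$ at every stage of the procedure.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $E=E(B)$ and $n_i=\lceil8^{-i}E\rceil$. There are at most $(eE/n_i)^{n_i}\le2^{5in_i}$ sets of $n_i$ edges in $B$. In Lemma \ref{lem:tails} with $t_e=2^{-i/6}$, each edge contributes $D2^{-100i}\le2^{-99i}$. By a union bound, the probability in Part 1 is at most $\prod_B\sum_{i\ge i_0}2^{-94in_i}$. Either $i\ge\frac16\log_2E$ or $n_i\ge\sqrt E$, and in both cases $in_i\ge\frac16\log_2E$. So $2^{-94in_i}\le2^{-22i}E^{-12}$, which proves Part 1.

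If $B$ is not heavy, then
\[
\sum_{e\subset B}(d_e^*)^{-12}\le4^{i_0}E+\sum_{i\ge i_0}4^{i+1}8^{-i}E\le(4^{i_0}+8)E.
\]
For both kinds of $u$ we have $\sum_e|\nabla_eu|^4\le C/E$. Part 2 follows from the Cauchy--Schwarz inequality.
\end{proof}

From now on we take $\eta=C_1m^{-2}$ in the definition of an unlucky attempt, and write $\eps=\eps(\eta)$. \emph{Every failed attempt is then unlucky or has a heavy box.}

\subsection{Few pins survive}

\begin{lemma}\label{lem:witness}
If $\theta$ is small enough, then $i_0$ is large enough, and then $m$ is large enough, we have $\PP[x\in\cP_k]\le L_k^{-4}$ for all $k\le\kappa$ and $x\in L_k\ZZ^2$.
\end{lemma}

\begin{proof}
Label the attempts of the first stage by their site $x$, and the others by $(k,x,i)$. We use three kinds of elementary events, with the following weights:
\begin{itemize}
\item a given edge is frozen, with weight $(2\theta)^{1/3}$;
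\item the attempt with a given label is made and is unlucky, with weight $\eps^{1/3}$;
\item a given box $B$ is heavy, with weight $2^{-i_0/3}E(B)^{-4}$.
\end{itemize}
A \emph{witness} is a finite set of elementary events in which the heavy boxes are disjoint. Its weight is the product of the weights of its elements, and it \emph{occurs} if they all occur.

For each kind separately, the probability that all the events of that kind in a witness occur is at most the cube of their joint weight. This follows from \eqref{eq:frozen}, from Lemma \ref{lem:unlucky} applied in the order of the attempts, and from Lemma \ref{lem:heavy}. The minimum of three numbers is at most their geometric mean. Hence \emph{a witness occurs with probability at most its weight}.

We construct by induction on $k$, for each $x\in L_k\ZZ^2$, a deterministic family of witnesses of total weight at most $L_k^{-4}$, one of which occurs whenever $x\in\cP_k$. Their edges, their heavy boxes and the sites of their attempts will lie in $B_{L_k}(x)$, and their attempts will precede level $k$.

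If $x\in\cP_0$, there is a defect $y$ within $L_0/2$ of $x$. So one of the four edges at $y$ is frozen, or the attempt at $y$ is unlucky, or $B_1(y)$ is heavy. These witnesses have total weight at most
\[
(L_0+1)^2\big(4(2\theta)^{1/3}+\eps^{1/3}+2^{-i_0/3}\big).
\]
We make this at most $L_0^{-4}$ by choosing first $\theta$, which fixes $\gamma$ and $D$, then $i_0$, which fixes $C_1$, and then $m$. We also arrange that $\eps\le2^{-210}$, so that $\eps^{J_k/3}\le\ell_k^{-7}$ for all $k$.

For the induction step write $\ell=\ell_k$ and $q=L_k^{-4}\le\ell^{-12}$. If $x'\in\cP_{k+1}$, then one of at most $2\ell^2$ points $x\in L_k\ZZ^2$ lies in $\cP_k$ and falls into one of three cases.
\begin{enumerate}
\item The point $x$ is crowded, because of one of at most $\ell^2$ points $y$. Take the union of a witness for $x$ and a witness for $y$. This is a witness, as $B_{L_k}(x)$ and $B_{L_k}(y)$ are disjoint. The total weight is at most $\ell^2q^2$.
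\item All $J_k$ attempts of level $k$ at $x$ are unlucky. Add these events to a witness for $x$. The total weight is at most $q\ell^{-7}$.
\item The box of one of these attempts is heavy. Take this single event as the witness. Each such box has $E(B)\ge L_k^2$, so the total weight is at most $J_kL_k^{-8}\le\ell q^2$.
\end{enumerate}
All these witnesses lie in $B_{L_{k+1}}(x')$. Their total weight is at most
\[
2\ell^2q\,\big(\ell^{-10}+\ell^{-7}+\ell^{-11}\big)\le q\ell^{-4}=L_{k+1}^{-4}.\qedhere
\]
\end{proof}

\subsection{Proof of roughness}

\begin{proof}[Proof of Proposition \ref{prop:rough}]
Consider the state at the end of the procedure, with constraints (a)--(d) for $k=\kappa$. Let $\Omega\in\cF$ be the event that $\cP_\kappa\cap B_n=\varnothing$ and $r_\kappa\le\sqrt n$.

Since $L_k\ge\ell_k^3$, we have $\ell_k^2L_k^{-4}\le L_{k+1}^{-5/2}$. As $n<2L_{\kappa+1}$, Lemma \ref{lem:witness} shows that $\cP_\kappa$ meets $B_n$ with probability at most $Cn^{-5/2}$. If $r_\kappa>\sqrt n\ge L_0$, then $\cP_k$ meets $B_{L_{k+1}/2}$ for some $k$ with $L_{k+1}>\sqrt n$. Summing over these $k$ gives
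\begin{equation}\label{eq:omega}
\PP[\Omega^c]\le Cn^{-5/4}.
\end{equation}

Work on $\Omega$. Let $\mathcal R$ be the set of powers of $4$ in $[\sqrt n,n/6]$, so that $|\mathcal R|\ge c\log n$. For $r\in\mathcal R$, let $k\le\kappa$ be maximal with $L_k\le10r$. Let $u_r$ be the function of Lemma \ref{lem:bump} with centre $0$, radius $r$ and the sets $X_0,\dots,X_{k-1}$. It equals $1$ on the core. It vanishes outside $B_{n/2}$, and so on the exterior and on the boxes in (c). For $k\le j<\kappa$ we have $L_{j+1}>10r$, so it also vanishes on the boxes $B_{R_j}(v)$ with $v\in X_j$. Therefore
\[
u=\frac1{|\mathcal R|}\sum_{r\in\mathcal R}u_r
\]
belongs to $G$ and satisfies $u(0)=1$.

The gradients of the functions $u_r$ have disjoint supports. By Lemma \ref{lem:heavy}, we have $Q(u)\le\eta/|\mathcal R|$ unless one of the boxes $B_{4r}$ with $r\in\mathcal R$ is heavy. The latter event has probability at most $Cn^{-12}$.

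Let $\sigma=\lfloor(|\mathcal R|/\eta)^{1/2}\rfloor\ge cm\sqrt{\log n}$. Suppose that $Q(u)\le\eta/|\mathcal R|$, and let $1\le i\le\sigma$. By \eqref{eq:hessian} we have $F(i)+F(-i)-2F(0)\le1$, and so
\[
e^{-H(\phi)}\le\tfrac12e^{1/2}\big(e^{-H(\phi+iu)}+e^{-H(\phi-iu)}\big)\le e^{-H(\phi+iu)}+e^{-H(\phi-iu)}.
\]
Integrate this over the coset, using \eqref{eq:state} and $iu\in G$. For every $j\in\ZZ$ we get
\[
\PP\big[\phi(0)=j,\ Q(u)\le\eta/|\mathcal R|\ \big|\ \cF\big]\le\PP\big[|\phi(0)-j|=i\ \big|\ \cF\big].
\]
Averaging over $i=1,\dots,\sigma$ bounds the left side by $1/\sigma$. Recall that $\phi(0)=h(0)$. Summing over $j\in I$ and using \eqref{eq:omega}, we conclude that
\[
\PP[h(0)\in I]\le\frac{C|I|}{m\sqrt{\log n}}+Cn^{-5/4}.
\]
Since $n$ is the integer part of a quarter of the distance between the two original points, this proves Proposition \ref{prop:rough}, and with it Theorems \ref{thm:main} and \ref{thm:transition}.
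\end{proof}

\end{document}
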